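\documentclass{article}
\usepackage[a4paper,hscale=0.7,vscale=0.75,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{mathtools}
\usepackage{amsthm,amssymb}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textsc{Step #1.}}
\DeclareMathOperator{\tr}{tr}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{hyp}{Hypothesis}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\begin{document}

\title{Exact order of growth of the scaling exponents\\
of a passive scalar in the Kraichnan model}
\author{Claude}
\date{Autonomous unpublished manuscript}
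\maketitle

\begin{abstract}
  We consider a randomly forced passive scalar transported, without
  molecular diffusion, by the incompressible Kraichnan velocity field
  on $\R^d$, $d\geq2$, with spatial H\"older exponent $\alpha<1/2$. We
  prove that, for large $p$, the scaling exponent of the structure
  function of order $p$ lies between two constant multiples of
  $(\log p)^{1-2\alpha}$. The proof is not perturbative. It rests on a
  coupling of Lagrangian particles conditionally on the velocity field,
  and on a bound for the dispersion of a large number of particles.
\end{abstract}

\section{Introduction}
Let $W$ be a Gaussian vector field on $\R^d$, $d\geq2$, which is
Brownian in time and, in space, homogeneous, isotropic,
divergence-free and of H\"older exponent $\alpha\in(0,1)$. The
Kraichnan model \cite{Kr68} of turbulent advection is the equation
\begin{equation}
  \label{eq:0}
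  d\theta+\circ\,dW\cdot\nabla\theta=dF,\qquad \theta(0)=0,
\end{equation}
where $F$ is a spatially smooth Gaussian source (the exact hypotheses
are in \S\ref{sec:model}). The small scales of $\theta$ are described
by the structure functions
\[
  S_p(r):=\E\abs[\big]{\theta(T,x)-\theta(T,y)}^p,\qquad r=\abs{x-y},
\]
which are expected to behave like $r^{\zeta_p}$ as $r\to0$. The purpose
of this paper is to find the order of growth of $\zeta_p$ when
$\alpha<1/2$. We show that there are constants $c,C>0$, depending only
on $d$ and $\alpha$, such that, for every large $p$,
\begin{equation}
  \label{eq:intro}
  c(\log p)^{1-2\alpha}
  \leq\liminf_{r\to0}\frac{\log S_p(r)}{\log r}
  \leq\limsup_{r\to0}\frac{\log S_p(r)}{\log r}
  \leq C(\log p)^{1-2\alpha}.
\end{equation}
This holds at every time $T>0$ and, if $d\geq3$, also in the stationary
state. In the notation $\xi=2\alpha$ of the physics literature,
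$\zeta_p\asymp(\log p)^{1-\xi}$ for all $0<\xi<1$.

The behaviour of $\zeta_p$ for large $p$ has been debated since the
1990s (see the survey \cite{FGV}). Dimensional analysis gives
$\zeta_p=p(1-\alpha)$. The expansions for small $\alpha$ \cite{GK} and
for large $d$ \cite{CFKL} correct this value, but they are not uniform
in $p$. Kraichnan's closure \cite{Kr94} gives growth of order
$\sqrt p$. Convergence of $\zeta_p$ to a finite limit was proposed by
Yakhot \cite{Yak}, was derived for large $d$ by Balkovsky and Lebedev
\cite{BL}, and was argued to be generic, on numerical grounds, in
\cite{CLMV1,CLMV2}. Chertkov \cite{Che} obtained a finite limit for
$\alpha>1/2$ from an instanton made of two separating drops of
particles. He observed that the drops are unstable for $\alpha<1/2$,
where his method gives no answer. A many-body approximation due to
Dombre \cite{Dom} gives growth of order $\log p$ for $d=2$, and recent
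simulations \cite{LCT} do not reach orders high enough to decide. None
of these predictions agrees with \eqref{eq:intro}.

On the rigorous side, solutions to the transport equation were
constructed by Le~Jan and Raimond \cite{LJR02,LJR04}, and stationary
correlation functions by Hakulinen \cite{Hak}. Anomalous dissipation
and the gain of $1-\alpha$ derivatives in mean square are proved in
\cite{Row,GGM,DGP}. Those works are based on the closed equation for
the two-point function, which does not determine high moments.
Thresholds in $W^{s,p}$, and structure functions integrated over space
and time, are studied in \cite{Wsp}. We are not aware of a published
result that determines the growth of $\zeta_p$ for any value of $d$ and
$\alpha$.

The exponent in \eqref{eq:intro} has the following origin. The value
$\theta(T,x)$ is an average over a cloud of backward trajectories
issued from $x$, and an increment is large when the clouds of $x$ and
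$y$ separate without mixing. An eddy that doubles their distance
$\lambda$ times faster than usual has probability about
$e^{-C\lambda}$. If $\alpha<1/2$, small eddies are faster than large
ones, and a particle can use them to move against the current. The
fraction of particles that cross from one cloud to the other is about
$\exp(-\lambda^{1/(1-2\alpha)})$. The moment of order $p$ is
insensitive to this leak only if it is at most of order $1/p$, which
leads to $\lambda\asymp(\log p)^{1-2\alpha}$.

The text is arranged as follows. In \S\ref{sec:model} we express the
structure functions through a seminorm on signed measures, and we
collect estimates for two particles. In \S\ref{sec:upper} we bound the
leak from below, by repeatedly keeping the better of two copies of a
particle, and deduce the upper bound for $S_p$. The construction is a
generalized coupling in the spirit of \cite{HMS}, with the velocity
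field held fixed. In \S\ref{sec:many} we bound the leak from above, by
showing that $N$ particles stay together for a time of order
$(\log N)^{2\alpha-1}$. A union bound over pairs would give only
$(\log N)^{-1}$. The gain comes from a version of Dudley's chaining
\cite{Dud} in which the nets are made of the particles themselves. The
lower bound for $S_p$ is derived in \S\ref{sec:lower}, where
Chertkov's picture of two drops is made rigorous up to the leak. The
main theorem is stated in \S\ref{sec:main}.


\section{The Kraichnan model as a flow of kernels}
\label{sec:model}

\subsection{Preliminaries}
The following assumptions are in force in the whole paper.
\begin{hyp}
  \label{hyp:1}
  (a) One has $d\geq2$ and $0<\alpha<1/2$. The field $W$ is centered
  Gaussian with $\E\,W(t,x)\otimes W(s,y)=(t\wedge s)Q(x-y)$, where
  \[
    Q(z)=\int_{\R^d}e^{ik\cdot z}\,
    \frac{I-k\otimes k/\abs{k}^2}{(1+\abs{k}^2)^{d/2+\alpha}}\,dk .
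  \]
  (b) The source $F$ is centered Gaussian and independent of $W$, with
  covariance $(t\wedge s)\chi(x-y)$, where $\chi\neq0$ is a radial,
  positive definite Schwartz function.
  (c) Either $0<T<\infty$, or $T=\infty$ and $d\geq3$.
\end{hyp}
We set
\[
  \beta:=\frac{1}{2-2\alpha}\in(1/2,1),\qquad D(z):=Q(0)-Q(z).
\]
The letters $c$, $C$ and the symbols $\lesssim$, $\asymp$ refer to
positive constants that depend only on $d$ and $\alpha$, unless other
parameters are shown as subscripts. The matrix $D$ is smooth off the
origin, has divergence-free columns, and satisfies
$D(z)\asymp(\abs{z}^{2\alpha}\wedge1)I$. By isotropy,
$D(z)z=D_L(\abs z)z$ for a scalar function $D_L$.

We write $\norm{\cdot}_q$ for the norm of $L^q(\Omega)$ and
$\norm{\mu}$ for the total variation of a signed measure. Integrable
functions are identified with measures, and
$f_\rho:=\rho^{-d}f(\cdot/\rho)$. Fix a smooth radial probability
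density $\psi$ supported in the unit ball, and let
$\varphi:=\psi_{1/2}*\psi_{1/4}*\cdots$. Then $\varphi$ has the same
properties as $\psi$, and
\begin{equation}
  \label{eq:phi}
  \varphi_\rho=\psi_{\rho/2}*\varphi_{\rho/2}.
\end{equation}

The next statement gathers the results of Le~Jan and Raimond that we
use (see \cite[\S10]{LJR02} and \cite{LJR04}).
\begin{thm}
  \label{thm:LJR}
  The field $W$ generates a measurable family of random Markov kernels
  $K_{s,t}(x)=K_{s,t}(x,\cdot)$, $s\leq t$, with the following
  properties, where $K_t:=K_{0,t}$.
  \begin{itemize}
  \item[\emph{(a)}] $K_{s,t}$ is a function of the increments of $W$ on
    $[s,t]$. For all $s\leq t\leq u$ and $x$, one has
    $K_{s,u}(x)=K_{s,t}K_{t,u}(x)$ almost surely. The law of $K$ is
    invariant under time shifts and under isometries of $\R^d$.
  \item[\emph{(b)}] For all $x_1,\dots,x_n\in\R^d$ there are, on an
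    extension of the probability space, continuous processes
    $X^1,\dots,X^n$, independent given $K$, such that $X^i_t$ has
    conditional law $K_t(x_i)$. They form a Feller process, called the
    $n$-point motion, and they are martingales with
    $d\langle X^i,X^j\rangle=Q(X^i-X^j)\,dt$.
  \item[\emph{(c)}] The separation $Z=X^1-X^2$ is a diffusion with
    generator $L=\operatorname{div}(D\nabla\,\cdot)$. Whatever its
    starting point, almost surely $Z_t\neq0$ for all $t>0$.
  \end{itemize}
\end{thm}
We denote the total variation distance between two kernels by
\[
  \Delta_{s,t}(x,y):=\tfrac12\norm[\big]{K_{s,t}(x)-K_{s,t}(y)}\in[0,1],
  \qquad \Delta_t:=\Delta_{0,t}.
\]

\subsection{Structure functions as seminorms}
The solution to \eqref{eq:0} is given by Duhamel's formula
\[
  \theta(T,x)=\int_0^T\!\!\int_{\R^d}\widehat K_{T-s}(x,dy)\,F(ds,y),
\]
where $\widehat K$ is generated by the reversed field
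$t\mapsto W(T-t)-W(T)$, and thus has the law of $K$. The case
$T=\infty$ stands for the stationary solution, in which the source has
acted for an infinite time.

Let $p\geq2$. For a finite signed measure $\mu$ on $\R^d$, set
$\abs{\mu}_\chi^2:=\iint\chi(x-y)\,\mu(dx)\mu(dy)$ and
\[
  \Phi_T(\mu):=\norm[\bigg]{\Bigl(\int_0^T\abs{\mu K_t}_\chi^2\,dt
  \Bigr)^{1/2}}_p .
\]
Since $\theta$ is Gaussian given $W$, one has
\begin{equation}
  \label{eq:Sp}
  S_p(\abs{x-y})=\gamma_p\,\Phi_T(\delta_x-\delta_y)^p,
\end{equation}
where $\gamma_p$ is the absolute moment of order $p$ of a standard
Gaussian variable.

\begin{lemma}
  \label{lm:Phi}
  The functional $\Phi_T$ is a seminorm, is invariant under isometries
  of $\R^d$, and is non-decreasing in $T$. Moreover,
  \begin{equation}
    \label{eq:conv}
    \Phi_T(\mu*\nu)\leq\norm{\nu}\,\Phi_T(\mu),\qquad
    \Phi_T(\nu)\lesssim_{p,T,\chi}\norm{\nu},
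  \end{equation}
  and, for $0<t<T$,
  \begin{equation}
    \label{eq:markov}
    \norm[\big]{\Phi_{T-t}(\mu K_t)}_p\leq\Phi_T(\mu)
    \leq\Phi_t(\mu)+\norm[\big]{\Phi_{T-t}(\mu K_t)}_p .
  \end{equation}
\end{lemma}
\begin{proof}
  Invariance follows from theorem~\ref{thm:LJR}(a). So does
  \eqref{eq:markov}, on splitting the time integral at $t$. The first
  bound in \eqref{eq:conv} is Minkowski's integral inequality combined
  with translation invariance. With $\mu=\delta_0$ it gives the second
  one, provided that $\Phi_T(\delta_0)<\infty$. This is clear if
  $T<\infty$. If $T=\infty$ and $d\geq3$, the radial function
  \[
    g(r):=\int_r^\infty\frac{1}{s^{d-1}D_L(s)}
    \int_0^s u^{d-1}\abs{\chi(u)}\,du\,ds
  \]
  is bounded and solves $Lg=-\abs\chi$ off the origin. By It\^o's
  formula and theorem~\ref{thm:LJR}(c), the mean of
  $\int_0^\infty\abs{\chi(Z_t)}\,dt$ is at most $\sup g$ for every
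  starting point. By Khasminskii's lemma all its moments are finite.
  Since $\abs{K_t(0)}^2_\chi=\E[\chi(Z_t)\mid K]$ with $Z_0=0$, Jensen's
  inequality gives $\Phi_\infty(\delta_0)<\infty$.
\end{proof}

\subsection{Estimates for two particles}
Fix $C_0$ such that $2\tr D(z)\leq C_0\abs{z}^{2\alpha}$ for all $z$.
\begin{lemma}
  \label{lm:mom}
  Let $\rho\geq0$ and let $M$ be a continuous $\R^d$-valued local
  martingale with $M_0=0$ and
  $d\tr\langle M\rangle\leq C_0(\rho+\abs M)^{2\alpha}\,ds$. Then, for
  all $q\geq2$ and $t>0$,
  \[
    \norm[\Big]{\sup_{s\leq t}\abs{M_s}}_q
    \lesssim\sqrt{qt}\,\rho^\alpha+(qt)^\beta .
  \]
  The same bound holds conditionally on the initial $\sigma$-algebra.
\end{lemma}
\begin{proof}
  By localization we may assume that the left-hand side, say $m$, is
  finite. The Burkholder--Davis--Gundy constant for continuous
  martingales is $O(\sqrt q)$, hence
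  $m\lesssim\sqrt{qt}\,(\rho^\alpha+m^\alpha)$. Young's inequality
  concludes the proof.
\end{proof}
The lemma applies to $Z-Z_0$ with $\rho=\abs{Z_0}$. It follows that, if
$\Gamma$ is any coupling of $K_t(x)$ and $K_t(y)$ that depends
measurably on $K$, then
\begin{equation}
  \label{eq:coupl}
  \Bigl(\E\int\abs{x'-y'}^q\,\Gamma(dx',dy')\Bigr)^{1/q}
  \lesssim\abs{x-y}+(qt)^\beta,\qquad q\geq2 .
\end{equation}
Indeed, draw a third point $x''$ from $K_t(x)$, independently of
$(x',y')$ given $K$. Both $(x',x'')$ and $(x'',y')$ are distributed as
two-point motions at time $t$, and \eqref{eq:coupl} follows by the
triangle inequality.

The next lemma says that a cloud of age $t$ has size $t^\beta$, and
that it hardly depends on displacements of its source that are much
smaller. Closely related estimates are proved in \cite{DGP}.
\begin{lemma}
  \label{lm:two}
  There is $c_0\in(0,1)$ such that, for all $t\in(0,1]$:
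  \begin{itemize}
  \item[\emph{(a)}] if $Z_0=0$, then $\E\abs{e\cdot Z_t}\geq c_0t^\beta$
    for every unit vector $e$;
  \item[\emph{(b)}] if $\abs{x-y}\leq c_0t^\beta$, then
    $\E\Delta_t(x,y)\leq1/2$.
  \end{itemize}
\end{lemma}
\begin{proof}
  Let $\ell:=t^\beta$ and let $P$ be the semigroup of $Z$. As $Z$ does
  not hit the origin, $P$ is the symmetric semigroup associated with
  the closure of the form $\mathcal E(f)=\int\nabla f\cdot D\nabla f$ on
  $C_c^\infty(\R^d\setminus\{0\})$. Let $n:=2d\beta>2$. The
  Caffarelli--Kohn--Nirenberg inequality \cite{CKN} states that
  $\norm{f}_{L^{2n/(n-2)}}\lesssim\norm{\abs z^\alpha\nabla f}_{L^2}$.
  Using it near the origin, and the usual Sobolev inequality elsewhere,
  we get
  $\norm f^2_{L^{2n/(n-2)}}\lesssim\mathcal E(f)+\norm f^2_{L^2}$.
  By Varopoulos' theorem (see \cite[\S2.4]{Dav}) this implies
  $\norm{P_t}_{L^1\to L^\infty}\lesssim t^{-n/2}$ for $t\leq1$. Writing
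  $LP_t=P_{t/3}(LP_{t/3})P_{t/3}$ and using the spectral theorem, we
  obtain
  \begin{equation}
    \label{eq:ultra}
    \norm{P_t}_{L^1\to L^\infty}\lesssim\ell^{-d},\qquad
    \norm{LP_t}_{L^1\to L^\infty}\lesssim t^{-1}\ell^{-d}.
  \end{equation}
  By the Feller property the first bound also holds at the starting
  point $0$. Hence $Z_t$ has a density bounded by $C\ell^{-d}$, and (a)
  follows by isotropy.

  For (b), let $\eps\leq\ell$ and $g:=P_t(\varphi_\eps*\varphi_\eps)$.
  This function is radial, bounded, continuous, and smooth off the
  origin. As $Lg=r^{1-d}(r^{d-1}D_Lg')'$, we have
  \[
    r^{d-1}D_L(r)g'(r)=\int_0^r s^{d-1}Lg(s)\,ds ,
  \]
  since a non-zero constant of integration would make $g$ unbounded.
  Let $r:=\abs{x-y}\leq\ell$ and $\mu:=K_t(x)-K_t(y)$. By
  \eqref{eq:ultra},
  \[
    \E\norm{\mu*\varphi_\eps}_{L^2}^2=2\bigl(g(0)-g(r)\bigr)
    \lesssim\ell^{-d}(r/\ell)^{2-2\alpha}.
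  \]
  For $A\geq1$ and $w\in\R^d$, the Cauchy--Schwarz inequality on the
  ball $B(w,2A\ell)$ gives
  \[
    \norm{\mu*\varphi_\eps}\lesssim
    (A\ell)^{d/2}\norm{\mu*\varphi_\eps}_{L^2}
    +\abs\mu\bigl(B(w,A\ell)^c\bigr).
  \]
  We integrate with respect to $K_t(x,dw)$, take expectations, use
  lemma~\ref{lm:mom} for the last term, and let $\eps\to0$. The result
  is $\E\norm\mu\lesssim A^{d/2}(r/\ell)^{1-\alpha}+A^{-1}$. It remains
  to take $A$ large and then $c_0$ small.
\end{proof}


\section{Upper bound for the structure functions}
\label{sec:upper}
We first show that the clouds of two points overlap well before the
natural time $\abs{x-y}^{2-2\alpha}$, and we quantify the overlap. This
estimate is then iterated over the scales.

\subsection{Overlap of two clouds}
\begin{prop}
  \label{prop:overlap}
  There is a constant $C_1$ such that, if $\lambda\geq1$,
  $0<r=\abs{x-y}\leq1$ and $t=r^{2-2\alpha}/\lambda$, then
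  \[
    \P\Bigl(\Delta_t(x,y)>1-\exp\bigl(-C_1\lambda^{1/(1-2\alpha)}\bigr)
    \Bigr)\leq2e^{-\lambda}.
  \]
\end{prop}
\begin{proof}
  We shall choose, in this order, a large constant $M\geq1$, an integer
  $A$ with $c_0A^\beta\geq M$, and a small constant $\kappa\in(0,1)$,
  all depending only on $d$ and $\alpha$. Set
  \[
    \eps:=(\kappa/\lambda)^{1/(1-2\alpha)},\quad \ell:=\eps r,\quad
    \tau:=\ell^{2-2\alpha},\quad
    n:=\lceil 8/(c_0\eps)\rceil,\quad m:=\lceil7\lambda\rceil .
  \]
  Then $\lambda\eps\leq\kappa$ and $\tau=\kappa\eps t$. Therefore
  \begin{equation}
    \label{eq:time}
    (n+Am)\tau\leq C\kappa(1+A)\,t\leq t
  \end{equation}
  if $\kappa$ is small.

  \step1 Given $K$, we define a Markov chain $(t_j,X_j,Y_j)$ started at
  $(0,x,y)$. Write $Z_j:=X_j-Y_j$. There are two kinds of move.
  \begin{itemize}
  \item \emph{Selection}, if $\abs{Z_j}>M\ell$. Set
    $t_{j+1}:=t_j+\tau$. Draw $X'$ and $X''$ from
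    $K_{t_j,t_{j+1}}(X_j)$ and $Y_{j+1}$ from $K_{t_j,t_{j+1}}(Y_j)$,
    independently. Let $X_{j+1}$ be the one among $X'$, $X''$ that has
    the smaller scalar product with $Z_j$.
  \item \emph{Coupling}, if $\abs{Z_j}\leq M\ell$. Set
    $t_{j+1}:=t_j+A\tau$. Draw $(X_{j+1},Y_{j+1})$ from a maximal
    coupling of $K_{t_j,t_{j+1}}(X_j)$ and $K_{t_j,t_{j+1}}(Y_j)$.
  \end{itemize}
  Let $n_j$ and $m_j$ be the numbers of selections and of couplings
  among the first $j$ moves. The chain is stopped at the first index
  $J$ such that $Z_J=0$, or $\abs{Z_J}>2r$, or $n_J=n$, or $m_J=m$. By
  \eqref{eq:time}, $t_J\leq t$. Each $t_j$ takes finitely many values,
  and on $\{t_j=s\}$ the history of the chain up to index $j$ is
  independent of the flow after time $s$.

  \step2 We show that $\P(Z_J\neq0)\leq e^{-\lambda}$. In this step,
  expectations are conditional on the history of the chain up to an
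  index $j<J$, but not on $K$.

  Consider a selection. Let $z:=Z_j$, $e:=z/\abs z$, $w:=Z_{j+1}-z$ and
  $\sigma:=\sqrt\tau\,\abs z^\alpha\geq\ell$. By the martingale property
  and lemmas~\ref{lm:two}(a) and~\ref{lm:mom},
  \[
    \E\,e\cdot w=-\tfrac12\E\abs{e\cdot(X'-X'')}\leq-\tfrac12c_0\ell,
    \qquad \norm w_q\lesssim q\sigma\quad(q\geq2).
  \]
  Since $M\ell<\abs z\leq2r$, we have
  \[
    \sigma^2/\abs z\leq M^{2\alpha-1}\ell,\qquad
    (\lambda\sigma/r)^2\leq2\kappa\lambda\eps\leq2\kappa^2 .
  \]
  In particular $\E e^{2\lambda\abs w/r}\leq2$ if $\kappa$ is small. The
  increment $G:=\abs{z+w}-\abs z$ satisfies $\abs G\leq\abs w$ and
  $G\leq e\cdot w+\abs w^2/(2\abs z)$. Using
  $e^u\leq1+u+u^2e^{\abs u}$, we get
  \[
    \E e^{\lambda G/r}\leq
    1-\lambda\eps\bigl(\tfrac12c_0-CM^{2\alpha-1}-C\kappa\bigr)
    \leq e^{-c_0\lambda\eps/4},
  \]
  provided that $M$ is large and $\kappa$ is small.

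  Consider now a coupling. By lemma~\ref{lm:two}(b) and the choice of
  $A$, $\P(Z_{j+1}\neq0)\leq1/2$. By \eqref{eq:coupl},
  $\norm{Z_{j+1}}_q\lesssim_{M,A}q\ell$. As $\lambda\ell/r\leq\kappa$,
  it follows that $\E e^{2\lambda\abs{Z_{j+1}}/r}\leq9/8$ if $\kappa$ is
  small. The Cauchy--Schwarz inequality gives
  \[
    \E\bigl[e^{\lambda\abs{Z_{j+1}}/r};\,Z_{j+1}\neq0\bigr]\leq3/4 .
  \]

  These two estimates show that
  \[
    \exp\bigl(\lambda\abs{Z_j}/r+c_0\lambda\eps n_j/4\bigr)\,
    (4/3)^{m_j}\,1_{\{Z_j\neq0\}},
  \]
  stopped at $J$, is a supermartingale. It starts at $e^\lambda$, and
  on $\{Z_J\neq0\}$ its final value is at least $e^{2\lambda}$. The
  claim follows.

  \step3 We now condition on $K$. Given the history of the chain,
  $Y_{j+1}$ has law $K_{t_j,t_{j+1}}(Y_j)$. The law of $X_{j+1}$ is
  $K_{t_j,t_{j+1}}(X_j)$ in a coupling, and is at most twice this
  measure in a selection. The flow property holds almost surely at the
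  points $X_j$ and $Y_j$, by the independence noted in step~1. Hence,
  for every bounded Borel function $f\geq0$, the sequence
  $K_{t_j,t}f(Y_j)$ is a martingale and $2^{-n_j}K_{t_j,t}f(X_j)$ is a
  supermartingale. The random measure
  \[
    \nu:=\E\bigl[K_{t_J,t}(X_J)\,1_{\{Z_J=0\}}\bigm|K\bigr]
  \]
  therefore satisfies $\nu\leq K_t(y)$ and $2^{-n}\nu\leq K_t(x)$, so
  that
  \[
    \Delta_t(x,y)\leq1-2^{-n}\,\P(Z_J=0\mid K).
  \]
  By step~2 and Markov's inequality, $\P(Z_J=0\mid K)\geq1/2$ outside
  an event of probability $2e^{-\lambda}$. Since
  $n+1\lesssim\lambda^{1/(1-2\alpha)}$, the proof is complete.
\end{proof}

\subsection{Moments of the total variation distance}
\begin{prop}
  \label{prop:TV}
  There are $c>0$ and $p_0$ such that, if $p\geq p_0$ and
  $h:=c(\log p)^{1-2\alpha}/p$, then
  \[
    \norm[\big]{\Delta_t(x,y)}_p\leq\bigl(\abs{x-y}/t^\beta\bigr)^h
    \qquad\text{for all }x,y\in\R^d,\ t\in(0,1].
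  \]
\end{prop}
\begin{proof}
  Define $\lambda$ by $\exp(C_1\lambda^{1/(1-2\alpha)})=\sqrt p$, so
  that $\lambda$ is a constant multiple of $(\log p)^{1-2\alpha}$. Let
  $\zeta:=a\lambda$ and $h:=\zeta/p$, where $a\in(0,1/2]$ is a constant
  to be chosen. We take $p$ so large that $\zeta\geq1$ and
  $\lambda\leq\sqrt p$.

  Let $0<r=\abs{x-y}\leq1$ and $s:=r^{2-2\alpha}/\lambda$.
  Proposition~\ref{prop:overlap} gives
  \[
    \E\Delta_s(x,y)^p\leq e^{-\sqrt p}+2e^{-\lambda}\leq3e^{-\lambda}.
  \]
  Let $\Gamma$ be a maximal coupling of $K_s(x)$ and $K_s(y)$, so that
  $\Gamma(x'\neq y')=\Delta_s(x,y)$. Set
  $I:=\int(\abs{x'-y'}/r)^h\,d\Gamma$. By H\"older's inequality,
  \[
    I^p\leq\Delta_s(x,y)^{p-1/2}
    \Bigl(\int(\abs{x'-y'}/r)^{2\zeta}\,d\Gamma\Bigr)^{1/2}.
  \]
  Since $(2\zeta s)^\beta\leq r$, \eqref{eq:coupl} and the
  Cauchy--Schwarz inequality yield $\E I^p\leq2e^{-\lambda/2}C^\zeta$.
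  If $a$ is small and $p$ is large, there is thus a number $\gamma<1$,
  independent of $x$ and $y$, such that
  \begin{equation}
    \label{eq:contr}
    2^h\norm I_p\leq\gamma,\qquad\norm{\Delta_s(x,y)}_p\leq\gamma .
  \end{equation}

  For $\eps>0$, let $B\leq1/\eps$ be the supremum of
  \[
    \frac{\norm{\Delta_t(x,y)}_p}{(\abs{x-y}/t^\beta)^h+\eps}
  \]
  over all $x\neq y$ and $t\in(0,1]$. The ratio is at most one if
  $r=\abs{x-y}\geq t^\beta$. If $r<t^\beta$, then $s\leq t/2$, and the
  flow property gives
  \[
    \Delta_t(x,y)\leq\int_{\{x'\neq y'\}}\Delta_{s,t}(x',y')\,d\Gamma .
  \]
  As $K_{s,t}$ is independent of $\Gamma$, Minkowski's inequality,
  applied conditionally on $\Gamma$, and \eqref{eq:contr} imply
  \[
    \norm{\Delta_t(x,y)}_p\leq
    B\,\norm[\big]{(2r/t^\beta)^hI+\eps\Delta_s(x,y)}_p
    \leq\gamma B\bigl((r/t^\beta)^h+\eps\bigr).
  \]
  Hence $B\leq\max(1,\gamma B)$, that is, $B\leq1$. Let $\eps\to0$.
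\end{proof}

\begin{cor}
  \label{cor:upper}
  For $p$ large and $r\leq1$,
  $S_p(r)\lesssim_{p,T,\chi}r^{c(\log p)^{1-2\alpha}}$.
\end{cor}
\begin{proof}
  Let $\mu:=\delta_x-\delta_y$ with $\abs{x-y}=r$. Since
  $\abs{\mu K_t}_\chi\leq2\chi(0)^{1/2}\Delta_t(x,y)$, and $2\beta h<1$
  for $p$ large,
  \[
    \Phi_1(\mu)^2\leq4\chi(0)\int_0^1\norm{\Delta_t(x,y)}_p^2\,dt
    \lesssim_{p,\chi}r^{2h}.
  \]
  This covers $T\leq1$. If $T>1$, \eqref{eq:conv} gives
  $\Phi_{T-1}(\mu K_1)\lesssim_{p,T,\chi}\Delta_1(x,y)$, and
  \eqref{eq:markov} yields $\Phi_T(\mu)\lesssim_{p,T,\chi}r^h$. The
  claim follows by \eqref{eq:Sp}.
\end{proof}


\section{Dispersion of many particles}
\label{sec:many}
The estimate of this section is the counterpart of
proposition~\ref{prop:overlap}. It uses only the size of the relative
quadratic variations, which will allow us to apply it after stopping
and after a change of measure.
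\begin{prop}
  \label{prop:many}
  For every $\eps\in(0,1)$ there is $c_\eps>0$, depending also on $d$
  and $\alpha$, with the following property. Let $N\geq3$ and $R>0$.
  Let $X^1,\dots,X^N$ be continuous $\R^d$-valued martingales, with
  deterministic initial values, such that
  \[
    \abs{X_0^i-X_0^1}\leq R/4,\qquad
    d\tr\langle X^i-X^l\rangle\leq C_0\abs{X^i-X^l}^{2\alpha}\,ds
  \]
  for all $i$ and $l$. If
  $t\leq c_\eps R^{2-2\alpha}(\log N)^{2\alpha-1}$, then, with
  probability at least $9/10$,
  \[
    \max_{i\leq N}\,\sup_{s\leq t}\,
    \abs[\big]{(X^i_s-X^i_0)-(X^1_s-X^1_0)}\leq\eps R .
  \]
\end{prop}
\begin{proof}
  After a translation and a scaling of space by $R$ and of time by
  $R^{2-2\alpha}$, we may assume that $R=1$ and that all particles
  start in $[0,1)^d$. Define $J$ by $2^{J-1}<\log N\leq2^J$, so that
  \begin{equation}
    \label{eq:tsmall}
    t\,2^{J(1-2\alpha)}\leq2c_\eps\leq1 .
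  \end{equation}

  \step1 We decompose each trajectory into $J+1$ levels. For
  $0\leq j\leq J$, divide $[0,t]$ into the $2^j$ intervals
  $I_{j,k}=[t_{j,k},t_{j,k+1}]$, where $t_{j,k}:=k2^{-j}t$. Divide
  $\R^d$ into the dyadic cubes $2^{-j}(v+[0,1)^d)$, $v\in\Z^d$, which we
  call $j$-cubes. At a given time, the \emph{leader} of an occupied
  cube is the particle of smallest index in it.

  Let $M^{i,j}$ be the continuous process that starts at $0$ and has,
  on $I_{j,k}$, the increments of the particle that at time $t_{j,k}$
  leads the $j$-cube containing $X^i$. Then $M^{i,0}=X^1-X^1_0$. Set
  $M^{i,J+1}:=X^i-X^i_0$ and $H^{i,j}:=M^{i,j+1}-M^{i,j}$. For a
  continuous path $f$, let
  \[
    V_j(f):=\sum_{k<2^j}\,\sup_{s\in I_{j,k}}\abs{f(s)-f(t_{j,k})}.
  \]
  Each $V_j$ is a seminorm and $V_j\leq V_{j+1}$. Therefore
  \begin{equation}
    \label{eq:chain}
    V_j(X^i-M^{i,j})\leq\sum_{l=j}^JV_l(H^{i,l}).
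  \end{equation}
  We have to bound the left-hand side for $j=0$.

  \step2 We describe the processes $H^{i,j}$, for $j<J$, by a family
  whose size does not depend on $N$. A \emph{code} of level $j$ is a
  deterministic sequence $n=(n_k)_{0\leq k<2^{j+1}}$ in $\Z^d$. It
  defines random indices $i_k$ as follows. Set $i_{-1}:=1$. At time
  $t_{j+1,k}$, take the $(j+1)$-cube containing particle $i_{k-1}$ and
  translate it by $2^{-j-1}n_k$. Let $i_k$ be the leader of the
  translated cube, or $i_k:=i_{k-1}$ if that cube is empty. Let also
  $i'_k$ be the leader, at time $t_{j,k}$, of the $j$-cube containing
  particle $i_{2k}$.

  Let $H^n$ start at $0$ and have the increments of
  $X^{i_{2k}}-X^{i'_k}$ on the first half of $I_{j,k}$, and those of
  $X^{i_{2k+1}}-X^{i'_k}$ on the second half. Each index is known at
  the time from which it is used, so $H^n$ is a martingale. At a time
  $s\in I_{j,k}$, the distance between the two particles in use is at
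  most
  \begin{equation}
    \label{eq:dist}
    C2^{-j}u_k+\abs{H^n(s)-H^n(t_{j,k})},\qquad u_k:=1+\abs{n_{2k+1}}.
  \end{equation}
  Indeed, they start in the same $j$-cube, and the change of particle
  at the midpoint causes a jump of size at most
  $2^{-j-1}(\abs{n_{2k+1}}+\sqrt d)$.

  Fix now an outcome $\omega$ and a particle $i$. There is a code $n$
  for which every translated cube is the one containing $X^i$. Since
  dyadic cubes are nested, $H^{i,j}(\omega)=H^n(\omega)$ for this code.
  We have $\abs{n_0}\lesssim2^j$. For $k\geq1$, particles $i$ and
  $i_{k-1}$ share a $(j+1)$-cube at time $t_{j+1,k-1}$, and the
  increment of their difference over $I_{j+1,k-1}$ is that of
  $X^i-M^{i,j+1}$. Summing over $k$, we get
  \[
    \sum_k\abs{n_k}\lesssim2^j\bigl(1+V_{j+1}(X^i-M^{i,j+1})\bigr).
  \]
  Call a code \emph{admissible} if $\sum_k\abs{n_k}\leq C'2^j$. For a
  suitable constant $C'$, we have shown that
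  \begin{equation}
    \label{eq:adm}
    V_{j+1}(X^i-M^{i,j+1})\leq1\quad\Longrightarrow\quad
    H^{i,j}=H^n\text{ for some admissible }n .
  \end{equation}
  The number of admissible codes is at most
  $e^{C'2^j}\bigl(\sum_{v\in\Z^d}e^{-\abs v}\bigr)^{2^{j+1}}\leq e^{C2^j}$.

  \step3 Fix an admissible code $n$ of level $j$. Set $\tau:=2^{-j}t$
  and $\sigma_j:=\sqrt\tau\,2^{-j\alpha}$. By \eqref{eq:tsmall},
  $\tau^\beta\leq2^{-j}$, hence
  $\tau^\beta=\sqrt\tau\,\tau^{\alpha\beta}\leq\sigma_j$. Let $\xi_k$ be
  the $k$-th term of $V_j(H^n)$. By \eqref{eq:dist} and
  lemma~\ref{lm:mom}, conditionally on the past at time $t_{j,k}$,
  \[
    \norm{\xi_k}_q\lesssim\sigma_j\bigl(\sqrt q\,u_k^\alpha+q^\beta\bigr)
    \lesssim\sigma_j(q+u_k),\qquad q\geq2 .
  \]
  Expanding the exponential, we see that the conditional mean of
  $e^{c\xi_k/\sigma_j}$ is at most $e^{u_k}$ if $c$ is small. Successive
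  conditioning gives
  \[
    \E\exp\bigl(cV_j(H^n)/\sigma_j\bigr)
    \leq\exp\Bigl(\sum_ku_k\Bigr)\leq e^{C2^j}.
  \]
  At level $j=J$ the same bound holds, with $u_k=1$, for each of the
  $N\leq e^{2^J}$ martingales $H^{i,J}$. Set
  \[
    a_j:=C''2^j\sigma_j=C''\sqrt t\;2^{j(1/2-\alpha)} .
  \]
  If $C''$ is large, Markov's inequality and a union bound show that,
  outside an event of probability $\sum_je^{-3\cdot2^j}<1/10$, one has
  $V_J(H^{i,J})\leq a_J$ for all $i$, and $V_j(H^n)\leq a_j$ for all
  $j<J$ and all admissible codes $n$ of level $j$.

  \step4 Since $\alpha<1/2$, \eqref{eq:tsmall} gives
  $\sum_{j\leq J}a_j\lesssim\sqrt{c_\eps}$. We choose $c_\eps$ so that
  this sum is at most $\eps$. On the event found in step~3 we have
  $V_j(H^{i,j})\leq a_j$ for all $i$ and $j$, by downward induction on
  $j$. Indeed, if this holds at the levels above $j$, then
  $V_{j+1}(X^i-M^{i,j+1})\leq1$ by \eqref{eq:chain}, and \eqref{eq:adm}
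  applies. Finally, \eqref{eq:chain} with $j=0$ is the required bound.
\end{proof}


\section{Lower bound for the structure functions}
\label{sec:lower}
We are going to double the distance between two clouds while keeping
almost all of their mass together. The mass that escapes cannot simply
be discarded, because over many scales it could cancel the contribution
of the rest. We control it by comparing its seminorm with the quantity
being estimated. In this section $\eta:=1/10$, and balls are closed.

\subsection{Separation of two clouds}
\begin{lemma}
  \label{lm:girs}
  There are constants $c_1\in(0,1)$ and $C_2$ with the following
  property. Let $N\geq3$, $\lambda:=(\log N)^{1-2\alpha}$,
  $0<R=\abs{a-b}\leq1$ and $t:=c_1R^{2-2\alpha}/\lambda$. Let
  $(X^i,Y^i)_{i\leq N}$ be the $2N$-point motion started from points
  $x_i\in B(a,\eta R)$ and $y_i\in B(b,\eta R)$, and set
  $w:=Y^1_t-y_1$. Then, with probability at least $e^{-C_2\lambda}$,
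  \[
    X^i_t\in B_+:=B\bigl(2a-b+w,\tfrac32\eta R\bigr),\qquad
    Y^i_t\in B_-:=B\bigl(b+w,\tfrac32\eta R\bigr)
    \qquad\text{for all }i.
  \]
\end{lemma}
\begin{proof}
  Let $e:=(a-b)/R$. Let $g$ be a smooth divergence-free field that
  equals $e$ on $B(0,1/4)$ and vanishes outside $B(0,1/2)$, for example
  the divergence of the matrix $(e\otimes z-z\otimes e)/(d-1)$
  multiplied by a fixed radial cutoff. Set
  \[
    f_s(z):=\frac Rt\,g\Bigl(\frac{z-X^1_s}{R}\Bigr).
  \]
  The squared norm of $f_s$ in $H^{d/2+\alpha}(\R^d)$ is at most
  $CR^{2-2\alpha}/t^2$. As $f_s$ is divergence-free, the Cauchy--Schwarz
  inequality in Fourier variables gives, for all finite families of
  points $z_l$ and of vectors $v_l$,
  \[
    \abs[\Big]{\sum_lv_l\cdot f_s(z_l)}^2\lesssim
    \frac{R^{2-2\alpha}}{t^2}\sum_{l,l'}v_l\cdot Q(z_l-z_{l'})v_{l'} .
  \]
  Let $(z_l)$ be the positions of the $2N$ particles at time $s$, and
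  let $\mathbf Q_s:=(Q(z_l-z_{l'}))_{l,l'}$. The inequality implies that
  $(f_s(z_l))_l=\mathbf Q_s^{1/2}u_s$ for a predictable process $u$ with
  $\int_0^t\abs{u_s}^2\,ds\lesssim\lambda/c_1$. On an extension of the
  probability space, the $2N$-point motion is the integral of
  $\mathbf Q^{1/2}$ with respect to a Brownian motion. By Girsanov's
  theorem there is a probability $\P'$, with
  $\E(d\P'/d\P)^2\leq e^{C\lambda/c_1}$, under which
  \[
    \widetilde X^i:=X^i-x_i-\int_0^\cdot f_s(X^i_s)\,ds,\qquad
    \widetilde Y^i:=Y^i-y_i-\int_0^\cdot f_s(Y^i_s)\,ds
  \]
  are martingales on $[0,t]$, with unchanged covariations.

  Let $\sigma$ be the first time at which one of
  $\abs{\widetilde X^i-\widetilde X^1}$,
  $\abs{\widetilde Y^i-\widetilde Y^1}$,
  $\abs{\widetilde X^1-\widetilde Y^1}$ reaches $\eta R/4$. As long as
  all $X^i$ lie in $B(X^1,R/4)$ and all $Y^i$ lie outside
  $B(X^1,R/2)$, the drift is $Re/t$ for the former and $0$ for the
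  latter. Before $\sigma$, this implies the stronger bounds
  \[
    \abs{X^i-X^1}\leq\tfrac94\eta R<R/4,\qquad
    \abs{Y^i-X^1}\geq\bigl(1-\tfrac52\eta\bigr)R>R/2 .
  \]
  By continuity, the drifts keep these values up to time
  $\sigma\wedge t$. In particular, the event in the statement contains
  $\{\sigma>t\}$.

  It also follows that each of the families $(x_i+\widetilde X^i)_i$
  and $(y_i+\widetilde Y^i)_i$, stopped at $\sigma\wedge t$, satisfies
  under $\P'$ the assumptions of proposition~\ref{prop:many}, which we
  apply with $\eps=\eta/5$. Moreover,
  $\tr\langle\widetilde X^1-\widetilde Y^1\rangle_{\sigma\wedge t}
  \lesssim tR^{2\alpha}\leq c_1R^2$, so that Doob's inequality controls
  the third quantity. If $c_1$ is small, we conclude that
  $\P'(\sigma>t)\geq7/10$. By the Cauchy--Schwarz inequality,
  $\P(\sigma>t)\geq(7/10)^2e^{-C\lambda/c_1}$.
\end{proof}

\subsection{The seminorm of a dipole}
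An \emph{$R$-dipole} is a difference $\mu-\nu$ of two probability
measures supported in balls $B(a,\eta R)$ and $B(b,\eta R)$,
respectively, with $\abs{a-b}=R$. Set
\[
  u_T(R):=\inf_{R\text{-dipoles}}\Phi_T(\mu-\nu),\qquad
  U_T(R):=\sup_{0<r\leq R}u_T(r),\qquad
  v_T(\rho):=\rho\,\Phi_T(\partial_1\varphi_\rho).
\]
These quantities are non-decreasing in $T$. By \eqref{eq:conv} they are
bounded functions of $R$ and $\rho$. Invariance under isometries and
Minkowski's inequality give, for $m,x,y\in\R^d$,
\begin{equation}
  \label{eq:lip}
  \Phi_T(m\cdot\nabla\varphi_\rho)=\frac{\abs m}{\rho}v_T(\rho),\qquad
  \Phi_T\bigl((\delta_x-\delta_y)*\varphi_\rho\bigr)
  \leq\frac{\abs{x-y}}{\rho}v_T(\rho).
\end{equation}
It is essential that the constants in the next lemma do not depend on
$p$.
\begin{lemma}
  \label{lm:dip}
  If $\abs{x-y}=R$, then
  $\sup_{\rho\leq R}v_T(\rho)\lesssim U_T(R)\leq2\Phi_T(\delta_x-\delta_y)$.
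  Moreover, $U_T(R)>0$.
\end{lemma}
\begin{proof}
  If $\abs{a-b}=r\leq R$, then $\delta_a-\delta_b$ is an $r$-dipole.
  Since $d\geq2$, there is a point at distance $R$ from both $a$ and
  $b$. The triangle inequality gives the upper bound for $U_T$.

  Let $\rho\leq R$ and $\eps\in(0,1)$, and let $\mu-\nu$ be an
  $\eps\rho$-dipole. We may assume that $b=0$, so that $\mu$ and $\nu$
  are supported in $B(0,2\eps\rho)$. The vector
  $m:=\int z\,(\mu-\nu)(dz)$ satisfies $\abs m\geq\eps\rho/2$. By
  Taylor's formula,
  \[
    (\mu-\nu)*\varphi_\rho=-m\cdot\nabla\varphi_\rho+
    \int\!\!\int_0^1(1-s)\bigl[(z\cdot\nabla)^2\varphi_\rho\bigr]
    (\cdot-sz)\,ds\,(\mu-\nu)(dz).
  \]
  By \eqref{eq:phi},
  $(z\cdot\nabla)^2\varphi_\rho
  =(z\cdot\nabla\psi_{\rho/2})*(z\cdot\nabla\varphi_{\rho/2})$. Hence
  \eqref{eq:conv} and \eqref{eq:lip} imply
  \[
    \tfrac12\eps\,v_T(\rho)\leq\Phi_T(\mu-\nu)+C\eps^2v_T(\rho/2).
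  \]
  Take the infimum over the dipoles and then the supremum over
  $\rho\leq R$. If $\eps$ is a small constant, the last term is absorbed
  by the left-hand side, and the first inequality follows.

  Finally, the one-point motion is a Brownian motion, so the mean of
  $(\partial_1\varphi_R)K_t$ is the convolution of $\partial_1\varphi_R$
  with a Gaussian density. Its Fourier transform is analytic and not
  identically zero, hence its seminorm $\abs{\cdot}_\chi$ is positive.
  By Jensen's inequality $v_T(R)>0$, and therefore $U_T(R)>0$.
\end{proof}

\begin{prop}
  \label{prop:doubling}
  There are $C$ and $p_0$ such that, if $p\geq p_0$, $R\leq1$ and
  $T>R^{2-2\alpha}$, then
  \[
    U_{T-R^{2-2\alpha}}(2R)\leq
    \exp\bigl(C(\log p)^{1-2\alpha}/p\bigr)\,U_T(R).
  \]
\end{prop}
\begin{proof}
  Let $N:=\lceil p^3\rceil+1$ and $\delta:=p^{-2}$, and let $\lambda$
  and $t$ be as in lemma~\ref{lm:girs}. Then
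  $\lambda\asymp(\log p)^{1-2\alpha}$, and $\lambda\geq2$ for $p$ large.
  Fix an $R$-dipole $\mu-\nu$, with centres $a$ and $b$.

  \step1 Apply lemma~\ref{lm:girs} with starting points drawn
  independently from $\mu$ and $\nu$. Given $K$ and $(y_1,Y^1_t)$, the
  pairs $(X^i_t,Y^i_t)$, $i\geq2$, are independent with law
  $\mu K_t\otimes\nu K_t$. Thus $\pi:=\mu K_t(B_+)\,\nu K_t(B_-)$
  satisfies $\E\pi^{N-1}\geq e^{-C_2\lambda}$, whence
  \[
    \P(\pi\geq1-\delta)\geq e^{-C_2\lambda}-e^{-p}.
  \]
  Define $\Lambda\geq0$ by
  \[
    \Lambda^2:=R^{-2}\int\abs{z-b-w}^2\,\bigl((\mu+\nu)K_t\bigr)(dz).
  \]
  Since $\abs{b+w-Y^1_t}\leq\eta R$ and $\lambda t\leq R^{2-2\alpha}$,
  Jensen's inequality and lemma~\ref{lm:mom} give
  $\norm\Lambda_\lambda\lesssim1$. Hence
  $\P(\Lambda>C_3)\leq(C/C_3)^\lambda$. If the constant $C_3$ and then
  $p$ are large, the event $G:=\{\pi\geq1-\delta,\ \Lambda\leq C_3\}$
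  satisfies
  \[
    \P(G)\geq\tfrac12e^{-C_2\lambda}.
  \]

  \step2 On $G$, let $\mu'$ and $\nu'$ be the normalized restrictions
  of $\mu K_t$ to $B_+$ and of $\nu K_t$ to $B_-$. Then
  \[
    (\mu-\nu)K_t=(1-\delta)(\mu'-\nu')+\delta(\mu''-\nu''),
  \]
  where $\mu''$, $\nu''$ are probability measures with
  $\delta\mu''\leq\mu K_t$ and $\delta\nu''\leq\nu K_t$. By the
  Cauchy--Schwarz inequality,
  \[
    \delta\iint\abs{z-z'}\,\mu''(dz)\,\nu''(dz')
    \leq\sqrt{2\delta}\,\Lambda R\lesssim R/p .
  \]
  Let $\rho:=\eta R/2$. Then $(\mu'-\nu')*\varphi_\rho$ is a
  $2R$-dipole. By \eqref{eq:lip} and lemma~\ref{lm:dip},
  \[
    \delta\,\Phi_{T-t}\bigl((\mu''-\nu'')*\varphi_\rho\bigr)
    \lesssim p^{-1}v_T(\rho)\lesssim p^{-1}U_T(R).
  \]
  Convolution with $\varphi_\rho$ does not increase $\Phi_{T-t}$.
  Therefore, on $G$,
  \[
    \Phi_{T-t}\bigl((\mu-\nu)K_t\bigr)\geq
    (1-\delta)\,u_{T-t}(2R)-Cp^{-1}U_T(R).
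  \]

  \step3 The right-hand side of the last inequality is deterministic.
  By \eqref{eq:markov} and step~1, it is at most
  $(2e^{C_2\lambda})^{1/p}\,\Phi_T(\mu-\nu)$. Taking the infimum over
  the $R$-dipoles, and recalling that $t\leq R^{2-2\alpha}$, we get
  \[
    u_{T-R^{2-2\alpha}}(2R)\leq
    \frac{(2e^{C_2\lambda})^{1/p}+Cp^{-1}}{1-p^{-2}}\,U_T(R)
    \leq e^{C\lambda/p}\,U_T(R).
  \]
  The same holds with any $r\leq R$ in place of $R$, and the claim
  follows by monotonicity in $T$.
\end{proof}

\begin{cor}
  \label{cor:lower}
  For $p$ large and $r\leq1$,
  $S_p(r)\gtrsim_{p,T,\chi}r^{C(\log p)^{1-2\alpha}}$.
\end{cor}
\begin{proof}
  Let $T_0:=(T\wedge2)/2$, and choose $R_0\leq1$ such that
  $\sum_{j\geq0}(2^{-j}R_0)^{2-2\alpha}\leq T_0$. Let $k\geq0$ be the
  smallest integer such that $2^kr>R_0$, so that
  $k\leq1+\log_2(1/r)$. Applying proposition~\ref{prop:doubling} with
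  $R=r,2r,\dots,2^{k-1}r$, we obtain
  \[
    U_{T_0}(R_0)^p\leq\exp\bigl(Ck(\log p)^{1-2\alpha}\bigr)\,U_T(r)^p .
  \]
  By lemma~\ref{lm:dip} and \eqref{eq:Sp}, the left-hand side is
  positive and $U_T(r)^p\leq2^p\gamma_p^{-1}S_p(r)$.
\end{proof}


\section{Growth of the scaling exponents}
\label{sec:main}
The two bounds can now be put together.
\begin{thm}
  \label{thm:main}
  Assume hypothesis~\ref{hyp:1}. There are positive constants $c$, $C$
  and $p_0$, depending only on $d$ and $\alpha$, such that, for every
  $p\geq p_0$ and every $r\in(0,1]$,
  \[
    r^{C(\log p)^{1-2\alpha}}\lesssim_{p,T,\chi}S_p(r)
    \lesssim_{p,T,\chi}r^{c(\log p)^{1-2\alpha}} .
  \]
  In particular, \eqref{eq:intro} holds.
\end{thm}
\begin{proof}
  This is the content of corollaries~\ref{cor:upper}
  and~\ref{cor:lower}. The constants in the exponents and the threshold
  for $p$ come from propositions~\ref{prop:TV} and~\ref{prop:doubling},
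  and do not involve $T$ or $\chi$.
\end{proof}

The theorem also gives the probability of the steepest fronts. In the
language of multifractals, the codimension attached to the H\"older
exponent $h$ diverges like $(\log(1/h))^{1-2\alpha}$ as $h\to0$.
\begin{cor}
  There are positive constants $c$, $C$ and $h_0$, depending only on
  $d$ and $\alpha$, such that, for every $h\in(0,h_0]$ and all
  sufficiently small $r=\abs{x-y}$,
  \[
    r^{C(\log(1/h))^{1-2\alpha}}\leq
    \P\bigl(\abs{\theta(T,x)-\theta(T,y)}\geq r^h\bigr)
    \leq r^{c(\log(1/h))^{1-2\alpha}} .
  \]
\end{cor}
\begin{proof}
  Denote the probability by $\pi$. Markov's inequality gives
  $\pi\leq r^{-1}S_{1/h}(r)$, whence the upper bound. With $p=h^{-2}$,
  the Cauchy--Schwarz inequality gives
  \[
    S_p(r)\leq r^{1/h}+S_{2p}(r)^{1/2}\pi^{1/2}.
  \]
  The function $S_{2p}$ is bounded and, if $h$ is small,
  $r^{1/h}=o(S_p(r))$ as $r\to0$. Hence
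  $\pi\gtrsim_{h,T,\chi}S_p(r)^2$ for small $r$, whence the lower bound.
\end{proof}

\begin{rmk}
  The arguments of \S\ref{sec:many} and \S\ref{sec:lower} remain valid
  for $\alpha=1/2$, with one change. In the proof of
  proposition~\ref{prop:many} the numbers $a_j$ are then all equal, so
  that the admissible time is $c_\eps R/(J+1)^2$. One can thus take
  $\lambda\asymp(\log\log p)^2$ in \S\ref{sec:lower}, and obtains
  $S_p(r)\gtrsim_{p,T,\chi}r^{C(\log\log p)^2}$. We do not claim that
  this exponent is optimal.
\end{rmk}

\begin{rmk}
  The constants in theorem~\ref{thm:main} depend on $d$. The theorem
  therefore does not contradict the formula of \cite{BL}, if that
  formula is read as a statement on the limit $d\to\infty$ with $p/d$
  fixed. Our proof does not show that $\zeta_p/(\log p)^{1-2\alpha}$
  has a limit.
\end{rmk}

\begin{thebibliography}{99}
\setlength{\itemsep}{-1pt}

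\bibitem{BL} E.~Balkovsky and V.~Lebedev, \emph{Instanton for the
  Kraichnan passive scalar problem}, Phys. Rev. E \textbf{58} (1998),
  5776--5795.

\bibitem{CKN} L.~Caffarelli, R.~Kohn, and L.~Nirenberg, \emph{First
  order interpolation inequalities with weights}, Compositio Math.
  \textbf{53} (1984), 259--275.

\bibitem{CLMV1} A.~Celani, A.~Lanotte, A.~Mazzino, and M.~Vergassola,
  \emph{Universality and saturation of intermittency in passive scalar
  turbulence}, Phys. Rev. Lett. \textbf{84} (2000), 2385--2388.

\bibitem{CLMV2} A.~Celani, A.~Lanotte, A.~Mazzino, and M.~Vergassola,
  \emph{Fronts in passive scalar turbulence}, Phys. Fluids \textbf{13}
  (2001), 1768--1783.

\bibitem{Che} M.~Chertkov, \emph{Instanton for random advection}, Phys.
  Rev. E \textbf{55} (1997), 2722--2735.

\bibitem{CFKL} M.~Chertkov, G.~Falkovich, I.~Kolokolov, and V.~Lebedev,
  \emph{Normal and anomalous scaling of the fourth-order correlation
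  function of a randomly advected passive scalar}, Phys. Rev. E
  \textbf{52} (1995), 4924--4941.

\bibitem{Dav} E.~B. Davies, \emph{Heat kernels and spectral theory},
  Cambridge University Press, 1989.

\bibitem{Dom} T.~Dombre, \emph{Bose-like condensation of Lagrangian
  particles and higher-order statistics in passive scalar turbulent
  advection}, arXiv:1008.3971.

\bibitem{DGP} T.~D. Drivas, L.~Galeati, and U.~Pappalettera,
  \emph{Anomalous dissipation and regularization in isotropic Gaussian
  turbulence}, arXiv:2509.10211.

\bibitem{Dud} R.~M. Dudley, \emph{The sizes of compact subsets of
  Hilbert space and continuity of Gaussian processes}, J. Funct. Anal.
  \textbf{1} (1967), 290--330.

\bibitem{FGV} G.~Falkovich, K.~Gaw\k{e}dzki, and M.~Vergassola,
  \emph{Particles and fields in fluid turbulence}, Rev. Mod. Phys.
  \textbf{73} (2001), 913--975.

\bibitem{GGM} L.~Galeati, F.~Grotto, and M.~Maurelli, \emph{Anomalous
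  regularization in Kraichnan's passive scalar model},
  arXiv:2407.16668.

\bibitem{GK} K.~Gaw\k{e}dzki and A.~Kupiainen, \emph{Anomalous scaling
  of the passive scalar}, Phys. Rev. Lett. \textbf{75} (1995),
  3834--3837.

\bibitem{HMS} M.~Hairer, J.~C. Mattingly, and M.~Scheutzow,
  \emph{Asymptotic coupling and a general form of Harris' theorem with
  applications to stochastic delay equations}, Probab. Theory Related
  Fields \textbf{149} (2011), 223--259.

\bibitem{Hak} V.~Hakulinen, \emph{Passive advection and the degenerate
  elliptic operators $M_n$}, Comm. Math. Phys. \textbf{235} (2003),
  1--45.

\bibitem{Kr68} R.~H. Kraichnan, \emph{Small-scale structure of a scalar
  field convected by turbulence}, Phys. Fluids \textbf{11} (1968),
  945--953.

\bibitem{Kr94} R.~H. Kraichnan, \emph{Anomalous scaling of a randomly
  advected passive scalar}, Phys. Rev. Lett. \textbf{72} (1994),
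  1016--1019.

\bibitem{LJR02} Y.~Le~Jan and O.~Raimond, \emph{Integration of Brownian
  vector fields}, Ann. Probab. \textbf{30} (2002), 826--873.

\bibitem{LJR04} Y.~Le~Jan and O.~Raimond, \emph{Flows, coalescence and
  noise}, Ann. Probab. \textbf{32} (2004), 1247--1315.

\bibitem{LCT} L.~Li, A.~L.~P. Considera, and S.~Thalabard,
  \emph{Simulating passive scalar advection in rough Kraichnan flows},
  arXiv:2608.29321.

\bibitem{Row} K.~Rowan, \emph{On anomalous diffusion in the Kraichnan
  model and correlated-in-time variants}, Arch. Ration. Mech. Anal.
  \textbf{248} (2024).

\bibitem{Yak} V.~Yakhot, \emph{Passive scalar advected by a rapidly
  changing random velocity field: probability density of scalar
  differences}, Phys. Rev. E \textbf{55} (1997), 329--336.

\bibitem{Wsp} \emph{A sharp $W^{s,p}$ threshold for Kraichnan's passive
  scalar}, preprint, arXiv:2612.46979.

\end{thebibliography}

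\end{document}
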